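\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}
\setlist[enumerate]{label=(\roman*)}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem*{claim}{Claim}
\theoremstyle{remark}
\newtheorem*{conventions}{Conventions}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\newcommand{\sHom}{\mathcal{H}om}
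\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\Db}{\mathsf D^b}
\newcommand{\Kn}{\mathsf K_0^{\mathrm{num}}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\bP}{\mathbf P}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\title{Mutations of Full Exceptional Collections on Rational Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the transitivity conjecture of Bondal--Polishchuk for the blow-up of the complex projective plane in any number of very general points: any two full exceptional collections, of arbitrary objects, are related by mutations and shifts. The main step is to show that each member of such a collection is, up to shift, a vector bundle or a line bundle on a $(-1)$-curve. No anticanonical divisor is needed. We deduce that on every rational surface over an algebraically closed field the classes of the full exceptional collections form a single orbit under mutations and sign changes. This extends results of Kuleshov--Orlov on del Pezzo surfaces and of Krah on surfaces of Picard rank at most $10$.
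\end{abstract}

\maketitle

\section{Introduction}

Orlov's formulae for projective bundles and blow-ups \cite{Orl92} give a full exceptional collection on each smooth projective rational surface over an algebraically closed field. Mutations produce many more, and the basic classification problem is whether they produce all. This is a case of the following conjecture.

\begin{conjecture}[{\cite[Conj.~2.2]{BP93}}]\label{conj}
Any two full exceptional collections of a triangulated category are related by mutations and shifts.
\end{conjecture}

The conjecture fails for certain Fukaya categories \cite{CHS23} and, by recent work of Nordskova \cite{Nor26}, for a weak Fano threefold. On the other hand, it holds for del Pezzo surfaces by Kuleshov--Orlov \cite{KO94} and for the Hirzebruch surface $\Sigma_2$ by Ishii--Okawa--Uehara \cite{IOU21}; see also \cite{Kul97}. These proofs depend on anticanonical divisors.

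Krah \cite{Kra22} approached the problem through the numerical Grothendieck group. He proved that for a rational surface $X$ with $\rk\Kn(X)\le 12$, any two exceptional bases of $\Kn(X)$ are related by mutations and sign changes. In higher rank he proved this up to an isometry of $\Kn(X)$. In the derived category, he obtained transitivity for collections of line bundles on the blow-up of $\bbP^2$ in $9$ very general points.

From $10$ general points on, there is no anticanonical divisor, and there are exceptional collections of maximal length which are not full \cite{Kra24,MXY26}. We show that the full collections nevertheless behave as they do on del Pezzo surfaces.

\begin{theorem}[Theorem~\ref{thm:sheaves}, Theorem~\ref{thm:transitive}]\label{thm:main}
Let $X$ be the blow-up of $\bbP^2_\bbC$ in any finite number of points in very general position.
\begin{enumerate}
\item Up to shift, every member of a full exceptional collection in $\Db(X)$ is a vector bundle or a line bundle on a $(-1)$-curve.
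\item Any two full exceptional collections in $\Db(X)$ are related by mutations and shifts.
\end{enumerate}
\end{theorem}

A deformation argument then removes both the bound on the rank and the isometry from Krah's numerical theorem, for the bases which come from full collections. Here the surface need not be general.

\begin{theorem}[Section~\ref{se:special}]\label{thm:numerical}
Let $X$ be a smooth projective rational surface over an algebraically closed field. The classes in $\Kn(X)$ of any two full exceptional collections are related by mutations and sign changes.
\end{theorem}

We call the exceptional bases in this orbit \emph{standard}. Thus there is a numerical obstruction to fullness on every rational surface: an exceptional collection of maximal length whose class is not standard has a nonzero phantom as its orthogonal complement. For line bundles on very general blow-ups there is no other obstruction.

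\begin{corollary}\label{cor:linebundles}
Let $X$ be as in Theorem~\ref{thm:main}. A numerically exceptional collection of line bundles of maximal length on $X$ is a full exceptional collection if and only if its class is standard.
\end{corollary}

For at most $9$ points every basis is standard, and we recover the fullness results of \cite{EL16,Kra22} for these surfaces. For $10$ points the non-full collection of \cite{Kra24} has a non-standard class by the corollary. So ``full'' cannot be replaced by ``of maximal length'' in Theorem~\ref{thm:numerical}.

By Perling's algorithm \cite{Per18,Kuz17}, a full exceptional collection of length at least $5$ can be mutated to contain an object of rank zero. The difficulty is that a complex of rank zero need not be supported on a curve. Theorem~\ref{thm:main}~(i) removes this difficulty, and part (ii) then follows by induction on the number of points, see Section~\ref{se:transitive}.

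To prove (i) for the first member $E_1$ of a collection, we blow up further general points. From the decompositions of their skyscraper sheaves we construct in Section~\ref{se:sheaves} two objects $E,F$ in the left orthogonal of $E_1$, such that the cone of a general morphism $E^a\to F^b$ has torsion along a curve through one of these points. This is the only step in the proof of (i) where fullness is used. In Section~\ref{se:cones} we show that the torsion of such a cone is supported on curves which are rational or of negative canonical degree. This torsion replaces the missing anticanonical divisor: by the results of Section~\ref{se:extensions}, it forces $\Ext^2$ to vanish between the cohomology sheaves of $E_1$.

Projections of skyscraper sheaves were used to study admissible subcategories of surfaces by Pirozhkov \cite{Pir23} and by Lin--Zhang \cite{LZ26b}. For collections of line bundles on non-rational surfaces, Lin--Zhang \cite{LZ26a} also use fullness to find a curve to contract, by a different method based on Kuznetsov's height.

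We do not settle Conjecture~\ref{conj} for rational surfaces in special position. There Theorem~\ref{thm:numerical} reduces it to comparing two full collections with the same classes, but the conclusion of Theorem~\ref{thm:main}~(i) can fail, see Example~\ref{ex:F3}.

\begin{conventions}
Surfaces are smooth, connected and projective. The base field is $\bbC$ except in Section~\ref{se:special}. Curves are integral, and rational curves may be singular. We write $K$ for the canonical class of the surface at hand and call a curve $D$ \emph{$K$-negative} if $K\cdot D<0$. Functors between derived categories are derived. The cohomology sheaves of a complex $A$ are $\cH^i(A)$, and $\cH^\bullet(A)$ is their direct sum. A sheaf $H$ is \emph{rigid} if $\Ext^1(H,H)=0$. In an exceptional collection, $\Ext^\bullet(E_i,E_j)=0$ for $i>j$. Mutations and exceptional bases are as in \cite[\S\,2]{Kra22}.

Points $p_1,\dots,p_k\in\bbP^2$ are in \emph{very general position} if, after a projective transformation, their $2k$ affine coordinates are algebraically independent over $\bbQ$.
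\end{conventions}

\section{Extensions and Torsion Sheaves}\label{se:extensions}

Let $S$ be a surface. A sheaf $T$ on $S$ of pure dimension one has a locally free resolution of length one. Its dual $T^\sharp\coloneqq\sExt^1(T,\cO_S)$ is again pure, $T^{\sharp\sharp}=T$, and Riemann--Roch and Serre duality give
\begin{equation}\label{eq:RR}
\chi(T(K))=\chi(T)+K\cdot c_1(T)=-\chi(T^\sharp).
\end{equation}

\subsection{Lifting extensions}
The next two lemmas are variants of arguments of Mukai \cite{Muk87}; compare \cite[\S\,2]{KO94}.

\begin{lemma}\label{lem:lift}
Let $A,A'\in\Db(S)$ and let $H,H'$ be coherent sheaves.
\begin{enumerate}
\item Every extension of $\cH^0(A)$ by $\cH^0(A')$ is obtained by applying $\cH^0$ to a triangle $A'\to A''\to A\to A'[1]$ whose last arrow is zero on cohomology sheaves.
\item Let $\tau H$ denote either the torsion subsheaf or the maximal subsheaf of finite length. Every extension of $\tau H$ by $\tau H'$ is obtained by applying $\tau$ to an extension of $H$ by $H'$.
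\item If $A$ is exceptional, then $\cH^\bullet(A)$ is rigid, and its torsion subsheaf is rigid and has no nonzero subsheaf of finite length.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Since $\Ext^{\ge3}$ vanishes between sheaves, we have
\[
\Hom(\tau_{>0}A,\cH^0(A')[2])=0=\Hom(\tau_{\ge0}A,(\tau_{<0}A')[2]).
\]
So the given class extends to $\tau_{\ge 0}A$ and then lifts to a morphism $\tau_{\ge0}A\to(\tau_{\le0}A')[1]$. This morphism is zero on cohomology for degree reasons. Compose it with $A\to\tau_{\ge0}A$ and $(\tau_{\le0}A')[1]\to A'[1]$. All truncation maps used are isomorphisms on $\cH^0$, so they do not change the induced extension.

(ii) By Serre duality $\Ext^2(H/\tau H,\tau H')=0$. Hence the class extends to $\Ext^1(H,\tau H')$. Its image in $\Ext^1(H,H')$ has the required property.

(iii) A morphism $A\to A[i]$ which is zero on cohomology is zero. Thus $\cH^\bullet(A)$ is rigid by (i), and so are both of its subsheaves in (ii). A sheaf $T_0$ of finite length has $\chi(T_0,T_0)=0$, so it is rigid only if it is zero.
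\end{proof}

For sheaves $A$ and $B$, all morphisms $A(-K)\to A$ and $B\to B(K)$ induce maps
\begin{equation}\label{eq:operators}
\sExt^1(A,B)\longrightarrow\sExt^1(A,B)(K).
\end{equation}
We denote their common kernel by $\sExt^1(A,B)^\circ$. If $\sHom(A,B)=0$, then $\Ext^1(A,B)=H^0(\sExt^1(A,B))$, and the same holds after twisting by $K$.

\begin{lemma}\label{lem:obstruction}
Let $0\to A\xrightarrow{i}H\xrightarrow{p}B\to0$ be exact, with $\sHom(A,B)=0$. Then the image of $\Ext^1(H,H)\to\Ext^1(A,B)$ contains $H^0(\sExt^1(A,B)^\circ)$.
\end{lemma}
\begin{proof}
Let $c\in\Ext^1(B,A)$ be the class of $H$. By Serre duality, the image is the annihilator of the classes $u\in\Ext^1(B,A(K))$ with $iup=0$. For such a class, $iu=\psi c$ with $\psi\colon A\to H(K)$. Since $\Hom(A,B(K))=0$, we have $\psi=i\phi$ with $\phi\colon A\to A(K)$. Then $i(u-\phi c)=0$, so $u=\phi c+c\phi'$ with $\phi'\colon B\to B(K)$. A section $e$ of $\sExt^1(A,B)^\circ$ satisfies $e\phi=0$ and $\phi'e=0$. Therefore $\tr(eu)=\tr(e\phi c)+\tr(\phi'ec)=0$.
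\end{proof}

Let $T$ be a torsion sheaf, let $D\subseteq\Supp T$ be a curve and let $\nu\colon\tilde D\to S$ be its normalization. Endomorphisms of $T$ act on the nonzero vector bundle $\nu^*T/\mathrm{torsion}$. Taking traces gives a map $\sEnd(T)\to\nu_*\cO_{\tilde D}$.

\begin{lemma}\label{lem:trace}
The induced map $\tr\colon H^1(\sEnd(T))\to H^1(\cO_{\tilde D})$ is surjective.
\end{lemma}
\begin{proof}
The identity has nonzero trace, so the map of sheaves has a cokernel of finite length. Its kernel has no $H^2$, being supported in dimension at most one.
\end{proof}

\subsection{Persistent torsion}

\begin{definition}
A coherent sheaf $H$ with torsion subsheaf $T$ has \emph{persistent torsion} if the natural map $\Ext^1(H,H)\to\Ext^1(T,H/T)$ is zero. We write $\bar T$ for the quotient of $T$ by its maximal subsheaf of finite length.
\end{definition}

\begin{proposition}\label{prop:slope}
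Let $S$ be rational and let $H$ have persistent torsion $T$. Put $G=H/T$ and assume that all curves in $\Supp T$ are $K$-negative. Then $\chi(I)\le0$ for every subsheaf $I\subseteq\sExt^1(\bar T,G)$.
\end{proposition}
\begin{proof}
The sheaf $\cE=\sExt^1(\bar T,G)$ is a subsheaf of $\sExt^1(T,G)$ which is preserved by the maps \eqref{eq:operators}. Put $\cE^\circ=\cE\cap\sExt^1(T,G)^\circ$. Lemma~\ref{lem:obstruction} gives $H^0(\cE^\circ)=0$.

For pure one-dimensional sheaves supported on $\Supp T$ we use the slope
\[
\mu(I)=\chi(I)/(-K\cdot c_1(I)).
\]
Twisting by $K$ lowers it by $1$, so $\Hom(\bar T(-jK),\bar T)=0$ for $j\gg0$. Likewise $\Hom(G,G(jK))=0$ for $j\gg0$, because $K$ has negative degree for some polarization of $S$. The maps \eqref{eq:operators} coming from $T$ commute with those coming from $G$. Hence all sufficiently long composites vanish on $\cE$, and every nonzero subsheaf of $\cE$ preserved by these maps meets $\cE^\circ$ nontrivially. Applying this to the maximal subsheaf of finite length, we see that $\cE$ is pure.

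If $\cE\ne0$, let $\cE_{\max}$ be the first step of its Harder--Narasimhan filtration. Comparing slopes gives $\Hom(\cE_{\max},\cE(K))=0$, so $\cE_{\max}\subseteq\cE^\circ$. Thus $H^0(\cE_{\max})=0$ and $\mu(\cE_{\max})\le0$, which is the assertion.
\end{proof}

\subsection{Exceptional objects}

\begin{proposition}\label{prop:dichotomy}
Let $S$ be a rational surface on which all rational curves are $K$-negative, and let $A\in\Db(S)$ be exceptional. Then either $\cH^\bullet(A)$ is locally free, or $A$ is a shift of a line bundle on a $(-1)$-curve.
\end{proposition}
\begin{proof}
Let $T$ be the torsion of $H=\cH^\bullet(A)$ and put $G=H/T$. By Lemma~\ref{lem:lift}, $H$ is rigid and $T$ is rigid and pure. Since $H^1(\sEnd(T))\subseteq\Ext^1(T,T)=0$, the curves in $\Supp T$ are rational by Lemma~\ref{lem:trace}. Hence they are $K$-negative.

Put $H'=\cH^\bullet(A^\vee)$. As $\sExt^2(H,\cO_S)=0$, there are exact sequences
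\[
0\to\sExt^1(H,\cO_S)\to H'\to\sHom(G,\cO_S)\to0,
\]
\[
0\to\sExt^1(G,\cO_S)\to\sExt^1(H,\cO_S)\to T^\sharp\to0.
\]
The sheaf $\sExt^1(G,\cO_S)$ has finite length, so it vanishes by Lemma~\ref{lem:lift}~(iii) for $A^\vee$. Thus $G$ is locally free, and $H'$ has torsion $T^\sharp$ with quotient $G^\vee$. Proposition~\ref{prop:slope} for $H$ and $H'$, together with \eqref{eq:RR}, gives
\[
0\ge\chi(T^\sharp\otimes G)+\chi(T\otimes G^\vee)=-\rk(G)\,K\cdot c_1(T).
\]
Therefore $T=0$ or $G=0$.

Assume $G=0$. The support of $A$ is connected since $A$ is indecomposable. Let $D$ be a component, let $T_D\subseteq T$ be the maximal subsheaf supported on $D$, and put $B=T/T_D$. Then $B$ is pure and $\sHom(T_D,B)=0$. If $B\neq0$, the sheaf $\sExt^1(T_D,B)$ has finite length $c_1(T_D)\cdot c_1(B)>0$. As in the previous proof, long composites of the maps \eqref{eq:operators} vanish on it. So $\sExt^1(T_D,B)^\circ$ has a nonzero section, and Lemma~\ref{lem:obstruction} contradicts the rigidity of $T$. Hence $\Supp A=D$. Now $1=\chi(A,A)=-c_1(A)^2$ gives $D^2=-1$, and $D$ is a $(-1)$-curve by adjunction.

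Let $z\in D$. On the surface obtained by contracting $D$, choose a smooth curve germ through the image of $D$ with tangent direction $z$. Its strict transform $i\colon\Gamma\to S$ meets $D$ transversally in $z$ alone, and $K\sim D\sim-\Gamma$ on a Zariski neighborhood of $D$. This gives a triangle $A(K)\to A\to i_*i^*A$. Both $\Ext^\bullet(A,A)$ and $\Ext^\bullet(A,A(K))$ are one-dimensional, so $\dim\Ext^\bullet_\Gamma(i^*A,i^*A)\le2$. But $i^*A$ is a nonzero sum of shifted sheaves of finite length on a smooth curve. It must therefore be a shift of $\cO_z$. Consequently, near $z$ the complex $A$ is a shift of $\cO_S/(g)$, where $g$ restricts to a uniformizer of $\Gamma$. So $g$ is a reduced equation of $D$. As $z$ was arbitrary, $A$ is a shifted line bundle on $D$.
\end{proof}

\section{Cones of General Morphisms}\label{se:cones}

The following theorem holds on every surface $S$.

\begin{theorem}\label{thm:cones}
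Let $E,F\in\Db(S)$ satisfy
\begin{equation}\label{eq:vanishing}
\Ext^1(E,E)=\Ext^1(F,F)=\Ext^2(F,E)=0,
\end{equation}
and let $t>0$ be rational. Let $b$ be a sufficiently large integer such that $a=tb$ is an integer, and let $R\colon E^a\to F^b$ be a general morphism. Then $\cH^0(\Cone R)$ has persistent torsion, and every curve in the support of its torsion is rational or $K$-negative.
\end{theorem}

\subsection{Kronecker modules}
Fix a finite-dimensional complex vector space $N$ and a rational number $t>0$. A \emph{module} over a field $\Omega\supseteq\bbC$ is a pair $M=(U,V)$ of finite-dimensional $\Omega$-vector spaces with a linear map $N\otimes_\bbC U\to V$. Put
\[
\theta(M)=t\dim U-\dim V.
\]
Following King \cite{Kin94}, we call $M$ \emph{semistable} if $\theta(M)=0$ and $\theta\le0$ on all submodules. The semistable modules form an abelian category of finite length. Its simple objects are called \emph{stable}.

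For any $M$, the submodules on which $\theta$ is maximal are closed under sums and intersections. Let $M_-$ be the smallest and $M_+$ the largest of them. Their formation commutes with field extensions. The module $\bar M=M_+/M_-$ is semistable, $\theta$ is positive on the nonzero quotients of $M_-$, and $\theta$ is negative on the nonzero submodules of $M/M_+$.

For integers $a=tb>0$, let $\bP$ be the affine space of $b\times a$ matrices with entries in $N$. Each $R\in\bP$ defines a map $R_M\colon U^a\to V^b$. We call a vector in $U^a$ \emph{spanning} if its components span $U$. Statements like the following are familiar in invariant theory; for the irreducibility compare \cite{HKV18}.

\begin{lemma}\label{lem:kronecker}
Let $\Omega$ be algebraically closed, and let $b$ be sufficiently large in terms of $t$, $\dim U$ and $\dim V$.
\begin{enumerate}
\item If $\theta<0$ on all nonzero submodules of $M$, then $R_M$ is injective for $R$ outside a subset of codimension at least two in $\bP_\Omega$. If $\theta>0$ on all nonzero quotients, the same holds for surjectivity.
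\item If $M$ is stable, then $\det R_M$ is an irreducible polynomial in $R$, and its zero set $W$ is unirational. For general $R\in W$, the kernels of $R_M$ and of its transpose are generated by spanning vectors.
\item If $\theta(M)=0$, then $M$ is semistable if and only if $\det R_M$ is not identically zero.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $0\ne U'\subseteq U$. If the components of $w\in U^a$ span $U'$, then the linear map $R\mapsto R_Mw$ has image $(NU')^b$. So the pairs $([w],R)$ with such a $w$ and $R_Mw=0$ form a vector bundle over an open subset of a projective space. Its total dimension is
\[
\dim\bP-1+b\,\theta(U',NU').
\]
The subspace $U'$ depends on a bounded number of parameters. Hence for large $b$, the subspaces with $\theta(U',NU')<0$ contribute a set of matrices of codimension at least two. This proves the first half of (i). The second half follows by transposition, which replaces $t$ by $1/t$.

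If $M$ is stable, only $U'=U$ remains, and $NU=V$. It contributes an irreducible rational variety of dimension $\dim\bP-1$. Thus $\det R_M$ is nonzero. It is homogeneous of positive degree, so $W$ is a hypersurface, and our variety dominates $W$ with finite general fibers. In particular $W$ is irreducible and unirational, and for general $R\in W$ the kernel is a line generated by a spanning vector $w$. The derivative of the determinant in the direction $\xi\in\bP$ is a nonzero multiple of the class of $\xi_Mw$ in $\coker R_M$. This is nonzero for some $\xi$, so the determinant is reduced. Transposition completes the proof of (ii).

For (iii), the determinant of a semistable module is the product of those of its stable factors. Conversely, $R$ is never injective on a submodule with $\theta>0$.
\end{proof}

\subsection{The family of cones}\label{se:family}
We start the proof of Theorem~\ref{thm:cones}. Put $N=\Hom(E,F)$, so that $\bP=\Hom(E^a,F^b)$. Write $Q_R=\Cone R$ and $H_R=\cH^0(Q_R)$, and let $T_R$ be the torsion of $H_R$. Representing a basis of $N$ by chain maps, we obtain a universal cone $\cQ$ on $\bP\times S$. Let $\cT$ be the torsion of $\cH^0(\cQ)$. Over a dense open subset of $\bP$, the sheaves $\cH^i(\cQ)$, $\cT$ and $\cH^0(\cQ)/\cT$ are flat, and the fiber of $\cT$ at $R$ is $T_R$.

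Let $R,R'\in\bP$ be arbitrary. By \eqref{eq:vanishing}, $\Ext^1(F,Q_{R'})=0$ and $\Hom(E^a,F^b)\to\Hom(E^a,Q_{R'})$ is surjective. So every morphism $Q_R\to Q_{R'}[1]$ factors as
\[
Q_R\to E^a[1]\xrightarrow{\ \xi\ }F^b[1]\to Q_{R'}[1]
\]
for some $\xi\in\bP$. By Lemma~\ref{lem:lift}, every extension of $H_R$ by $H_{R'}$ is therefore of the form
\begin{equation}\label{eq:block}
\cH^0\left(\Cone\begin{pmatrix}R'&\xi\\0&R\end{pmatrix}\right),\qquad\xi\in\bP,
\end{equation}
and every extension of $T_R$ by $T_{R'}$ is the torsion of such a sheaf.

If $R=R'$ is general, then \eqref{eq:block} is the restriction of $\cH^0(\cQ)$ to the tangent vector $R+\eps\xi$. It contains the restriction of $\cT$, which is an extension of $T_R$ by itself. Hence $H_R$ has persistent torsion.

Next we describe $T_R$ locally. The generic fibers of $\cH^0(E)$ and $\cH^0(F)$ form a module $M$ over $\bbC(S)$. We take $b$ so large that Lemma~\ref{lem:kronecker} applies to all modules of dimension at most that of $M$. Choose a dense open subset $S^\circ\subseteq S$ on which $\cH^\bullet(E)$ and $\cH^\bullet(F)$ are locally free, and on which $M_\pm$ extend to pairs of subbundles whose fibers are $M(z)_\pm$. Here $M(z)$ denotes the fiber at $z$. Then $\bar M$ extends to a pair of vector bundles $(\cU,\cV)$ on $S^\circ$.

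Call $(R,z)\in\bP\times S^\circ$ \emph{regular} if $R$ is surjective on $M_-(z)$ and injective on $(M/M_+)(z)$. By Lemma~\ref{lem:kronecker}, the non-regular pairs have codimension at least two in each $\bP\times\{z\}$. So for general $R$, all but finitely many $z\in S^\circ$ give regular pairs. If $(R,z)$ is regular and $\det R_{\bar M}\ne0$ in $\bbC(S)$, then
\begin{equation}\label{eq:local}
T_R=\coker(R\colon\cU^a\to\cV^b)\quad\text{near }z.
\end{equation}
Indeed, near $z$ the cokernel of $R$ on $M_-$ is zero, $R$ is injective with locally free cokernel on $M/M_+$, and the quotient of $H_R$ by the cokernel on $M$ embeds in $\cH^1(E)^a$. The same description applies to the block matrices in \eqref{eq:block}.

We call $z$ a \emph{crossing} of $R$ and $R'$ if both $(R,z)$ and $(R',z)$ satisfy the hypotheses of \eqref{eq:local}, and $z$ is an isolated point of $\Supp T_R\cap\Supp T_{R'}$. For any finite set $Z$ of crossings, the map
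\begin{equation}\label{eq:crossing}
\bP\longrightarrow\bigoplus_{z\in Z}\Ext^1_{\cO_{S,z}}(T_{R,z},T_{R',z}),\qquad
\xi\longmapsto\bigl[\cU^a\xrightarrow{\xi}\cV^b\to T_{R'}\bigr]
\end{equation}
is surjective. To see this, note that the target is a direct summand of $H^0(\sExt^1(T_R,T_{R'}))$. The group $\Ext^1(T_R,T_{R'})$ surjects onto the latter because $H^2(\sHom(T_R,T_{R'}))=0$. Finally, all classes in this group come from \eqref{eq:block}.

For general $R$, each curve in $\Supp T_R$ is a component of the fiber over $R$ of one of finitely many prime divisors $\cD\subseteq\Supp\cT$ which dominate $\bP$. Fix $\cD$ and a general point $(R,z)\in\cD$. Let $D\subseteq S$ and $W\subseteq\bP$ be the components through this point of the two fibers of $\cD$. It suffices to prove that $D$ is rational or $K$-negative.

If $\cD$ does not dominate $S$, then $\cD=\bP\times D$ and $W=\bP$. Otherwise $(R,z)$ is regular, and by \eqref{eq:local}, $W$ is the determinantal hypersurface of a stable factor of $\bar M(z)$. In both cases $W$ is unirational. The condition $W\times D\subseteq\cD$ is constructible in $(R,z)$, so it either holds or fails at the general point. We treat the two cases in turn.

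\subsection{Fixed curves}
Assume $W\times D\subseteq\cD$. We show that $D$ is rational. Keeping $z$ and $D$, we may take $R$ general in $W$. Let $\nu\colon\tilde D\to S$ be the normalization of $D$. The rule
\[
R\longmapsto\det(\nu^*T_R/\mathrm{torsion})
\]
defines a morphism $\gamma$ from a dense open subset of $W$ to $\Pic(\tilde D)$. It is constant because $W$ is unirational.

A class $\alpha\in H^1(\sEnd(T_R))$ defines a locally trivial first-order deformation of $T_R$. By \eqref{eq:block}, this deformation is the restriction of $\cT$ to some tangent vector $R+\eps\xi$. We check that $\xi$ is tangent to $W$. This is clear if $W=\bP$. Otherwise let $f$ be an equation of $\cD$ near $(R,z)$. By generic smoothness, $f(R,-)$ and $f(-,z)$ are reduced equations of $D$ and $W$. The Fitting ideal of $\cT$ near $(R,z)$ is $(f^m)$ for some $m\geq1$, and a locally trivial deformation does not change the Fitting ideal. Hence $f(R,-)$ divides $(\partial_\xi f)(R,-)$. In particular $(\partial_\xi f)(R,z)=0$, as required.

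The induced deformation of the determinant has class $\tr(\alpha)$. Thus $\tr(\alpha)=d\gamma(\xi)=0$ for all $\alpha$, and Lemma~\ref{lem:trace} gives $H^1(\cO_{\tilde D})=0$.

\subsection{Moving curves}
Assume now $W\times D\not\subseteq\cD$. We show that $D$ is $K$-negative. Near $z$ the support of $T_R$ is the curve $D$, and by assumption this curve varies with $R\in W$. So if $(R',z)$ satisfies the hypotheses of \eqref{eq:local} and $z\in\Supp T_{R'}$, then $z$ is a crossing of $R'$ and a general $R\in W$.

\smallskip
\emph{Step 1: Reduction to a stable module.}
The zero set of $\det R_{\bar M}$ in $\bP\times S^\circ$ has finitely many components of the form $W'\times S^\circ$. Call a stable factor of $\bar M(z)$ \emph{constant} if its determinantal hypersurface is one of these $W'$. The factor defining $W$ is not constant.

\begin{claim}
A composition series of $\bar M(z)$ has only one non-constant factor.
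\end{claim}

Suppose there is a second one, with hypersurface $W'$; we allow $W'=W$. Take $R'\in W'$ and $R\in W$ general. Then $z$ is a crossing of $R$ and $R'$. Let $M'\subseteq\bar M(z)$ be a member of the series which separates the two factors. After possibly exchanging $R$ and $R'$, the matrix $R$ is singular on $M'$ and $R'$ is singular on $\bar M(z)/M'$. Choose a nonzero vector $w$ in the kernel of the former and a nonzero functional $\lambda$ on the cokernel of the latter. Then
\[
(\phi\colon\cU^a_z\to\cV^b_z)\longmapsto\lambda(\phi(z)w)
\]
descends to a nonzero functional on $\Ext^1(T_{R,z},T_{R',z})$. It vanishes on all $\xi\in\bP$, since $M'$ is a submodule. This contradicts the surjectivity of \eqref{eq:crossing} and proves the claim.

As $z$ is general, the claim also holds for $\bar M$ over the algebraic closure of $\bbC(S)$. Over this field, let $M_1\subseteq\bar M$ be the largest semistable submodule with only constant factors. Then $\bar M/M_1$ has a unique stable submodule $M_2/M_1$, which is the non-constant factor. By uniqueness, $M_1$ and $M_2$ are defined over $\bbC(S)$. After shrinking $S^\circ$, every $R$ outside the constant hypersurfaces is bijective on all fibers of $M_1$ and of $\bar M/M_2$. For such $R$, we may thus replace $M_-$ and $M_+$ by the preimages of $M_1$ and $M_2$ without affecting regularity, \eqref{eq:local} or \eqref{eq:crossing}. So we assume from now on that all fibers of $(\cU,\cV)$ over $S^\circ$ are stable.

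\smallskip
\emph{Step 2: A semistable model.}
We use Langton's method \cite{Lan75} to extend $(\cU,\cV)$ to a blow-up $S'$ of $S$, with centers outside $S^\circ$, so that all fibers are semistable.

Start with any extension to vector bundles on $S$ such that $N\cU\subseteq\cV$. The determinants of the maps $R\colon\cU^a\to\cV^b$ are sections of a line bundle of class
\[
\beta=b\,c_1(\cV)-a\,c_1(\cU).
\]
By Lemma~\ref{lem:kronecker}~(iii), their common zeros are the points where the fiber is not semistable. Suppose this set contains a curve $C$. Then the fiber at the generic point of $C$ has a submodule $M'$ with $\theta(M')>0$. Replace $\cU$ and $\cV$ by the subsheaves of sections whose value at this generic point lies in $M'$. These are reflexive, hence locally free, and $\beta$ becomes $\beta-b\,\theta(M')C$. Since $\beta$ remains effective, this process stops. Then the determinants have no common curve of zeros, so $\beta^2\ge0$.

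If a common zero remains, blow it up, pull back the bundles, and repeat the process along the exceptional curve $\ell$. The new class is the pullback of $\beta$ minus a positive multiple of $\ell$. So the non-negative integer $\beta^2$ decreases, and after finitely many blow-ups we obtain $S'$.

For general $R$, let $Y_R\subseteq S'$ be the divisor of the determinant and let $L_R$ be the cokernel:
\[
0\to\cU^a\xrightarrow{\ R\ }\cV^b\to L_R\to0.
\]
The divisors $Y_R$ have no common point. By Lemma~\ref{lem:kronecker}~(ii), the total divisor in $\bP\times S'$ is therefore integral, and it is the strict transform of $\cD$. Hence a general $Y_R$ is reduced, and all its components have the same canonical degree. The sheaf $L_R$ is a pure $\cO_{Y_R}$-module. Taking a strict transform does not decrease the canonical degree, so it suffices to prove $K_{S'}\cdot Y_R<0$.

\smallskip
\emph{Step 3: Two vanishing statements.}
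We now work on $S'$. Let $(R,z)\in\cD$ be general and let $R'\in W$ be general. Such triples $(R,R',z)$ form an irreducible variety of dimension $2\dim\bP$. Since $z$ is a crossing, this variety is generically finite over $\bP\times\bP$, hence dominant. Thus $(R,R')$ is a general pair.

Only finitely many points of $Y_R$ lie outside $S^\circ$ or are non-regular for $R$. As the family has no common point, a general $Y_{R'}$ avoids them and contains no component of $Y_R$. The same holds with $R$ and $R'$ exchanged. Therefore $Y_R\cap Y_{R'}$ is a finite set of crossings, and $\Ext^1(L_R,L_{R'})$ is the target of \eqref{eq:crossing} for this set. So every class in $\Ext^1(L_R,L_{R'})$ is induced by a morphism $\cU^a\to\cV^b$.

Write $L=L_R$. It follows that $\Ext^1(L,\cV^b)\to\Ext^1(L,L_{R'})$ is surjective, so $R'$ induces an injection $\Ext^2(L,\cU^a)\to\Ext^2(L,\cV^b)$. By Serre duality, every morphism $\cU^a\to L(K)$ factors through $R'$. Its fiber at $z$ thus kills the kernel of $R'(z)$, which contains a spanning vector by Lemma~\ref{lem:kronecker}~(ii). Applying this to the composites of the projections $\cU^a\to\cU$ with any $\eta\colon\cU\to L(K)$, we get $\eta(z)=0$. This holds at general points of all components of the reduced divisor $Y_R$. Since $L$ is pure, we conclude that
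\begin{equation}\label{eq:H0}
H^0(\cU^\vee\otimes L(K))=0.
\end{equation}

The transposed matrices have cokernels $L_R^\sharp$ and $L_{R'}^\sharp$, and $\Ext^1(L_R^\sharp,L_{R'}^\sharp)=\Ext^1(L_{R'},L_R)$. So the same argument gives $H^0(\cV\otimes L^\sharp(K))=0$, which by Serre duality means $H^1(\cV^\vee\otimes L)=0$. By stability, $N\otimes\cV^\vee\to\cU^\vee$ is surjective over $S^\circ$. After tensoring with $L$ its cokernel has finite length, and we obtain
\begin{equation}\label{eq:H1}
H^1(\cU^\vee\otimes L)=0.
\end{equation}
Moreover $H^0(\cU^\vee\otimes L)\ne0$, because $N\otimes\cU\to\cV$ is surjective over $S^\circ$. Now \eqref{eq:H0} and \eqref{eq:H1} give
\[
-\rk(\cU)\,K\cdot Y_R=\chi(\cU^\vee\otimes L)-\chi(\cU^\vee\otimes L(K))>0.
\]
This completes the proof of Theorem~\ref{thm:cones}.\qed

\section{Proof of Theorem~\ref{thm:main}~(i)}\label{se:sheaves}

In this section and the next, $X$ is the blow-up of $\bbP^2$ in points $p_1,\dots,p_k$ in very general position. We recall a known consequence of this assumption.

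\begin{lemma}[{\cite[\S\,4]{GP98}, cf.\ \cite[Prop.~2.4]{dF05}}]\label{lem:rationalcurves}
Every rational curve on $X$ is $K$-negative.
\end{lemma}
\begin{proof}
Let $\beta$ be the class of a rational curve. The configurations of $k$ distinct points for which $\beta$ is represented by a stable map of genus zero form a closed, projectively invariant set defined over $\bbQ$. It contains $(p_1,\dots,p_k)$, so it contains all configurations. Choose the points on a smooth cubic, so that the Picard group of the blow-up injects into that of the strict transform $\Gamma\in|-K|$. Every rational curve on this blow-up is distinct from $\Gamma$ and meets it. Hence $-K\cdot\beta>0$.
\end{proof}

\subsection{Objects constructed from skyscraper sheaves}

\begin{proposition}\label{prop:construction}
Let $(E_1,\dots,E_n)$ be a full exceptional collection on $X$ and let $Z\subsetneq X$ be closed. There are a blow-up $\pi\colon S\to X$, objects $E,F\in\Db(S)$ and a rational number $t>0$ with the following properties.
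\begin{enumerate}
\item $S$ is a blow-up of $\bbP^2$ in points in very general position.
\item The objects $E$ and $F$ satisfy \eqref{eq:vanishing}, and $\Ext^\bullet(E\oplus F,\pi^*E_1)=0$.
\item For large $a=tb$ and general $R\colon E^a\to F^b$, the support of the torsion of $\cH^0(\Cone R)$ contains the strict transform of a curve $D\subseteq X$ with $D\not\subseteq Z$.
\end{enumerate}
\end{proposition}
\begin{proof}
Enlarge $Z$ so that all $\cH^\bullet(E_j)$ are locally free outside $Z$. Call a subset of $X$ \emph{thin} if it lies in a countable union of curves.

\smallskip
\emph{Step 1: Truncating a skyscraper sheaf.}
Order the pairs $(j,d)\in\{1,\dots,n\}\times\bbZ$ by
\[
(j,d)\prec(j',d')\quad\Longleftrightarrow\quad j>j',\ \text{ or }\ j=j'\text{ and }d<d'.
\]
Then
\begin{equation}\label{eq:order}
\Hom(E_j[d],E_{j'}[d'])=0\quad\text{if }(j,d)\prec(j',d').
\end{equation}
Let $x\notin Z$. Since the collection is full, $\cO_x$ has a finite filtration $0=C^0\to C^1\to\dots\to C^l=\cO_x$ whose successive cones have the form $E_j[d]^{\oplus r}$, with strictly increasing indices $(j,d)$. Let $C^{i+1}$ be the first term such that the stalk $\cH^q(C^{i+1})_x$ has nonzero torsion for some $q$, and let $(j,d)$ be the index of the cone of $C^i\to C^{i+1}$.

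We have $j\ge2$. Indeed, let $C'$ be the term reached after all factors with $j\geq2$. The cone $P'$ of $C'\to\cO_x$ lies in $\langle E_1\rangle$, so its cohomology is locally free near $x$. There we get an exact sequence $0\to\cH^{-1}(P')\to\cH^0(C')\to\cO_x\to0$. It splits locally because $\sExt^1(\cO_x,\cO_X)=0$. So $\cH^0(C')_x$ has torsion.

There are countably many triples $(j,d,q)$. Fix one which occurs for all $x$ in a non-thin set $\Theta\subseteq X\smallsetminus Z$, and put $A=E_j[d-1]$. For $x\in\Theta$, put $C_x=C^i$ and $P_x=\Cone(C_x\to\cO_x)$. The factors of $C_x$ have indices $\prec(j,d)$ and those of $P_x$ have indices $\succeq(j,d)$. By \eqref{eq:order} and $j\ge2$,
\begin{equation}\label{eq:CP}
\Hom(C_x,P_{x'})=0,\qquad\Ext^2(C_x,A)=0,\qquad\Ext^\bullet(A\oplus C_x,E_1)=0
\end{equation}
for all $x,x'\in\Theta$.

We have a triangle $A^{\oplus r}\to C_x\to C^{i+1}$. Let $N_x\subseteq\Hom(A,C_x)$ be the span of the components of its first arrow. The first factor of $P_x$ is $A[1]^{\oplus r}$, and by \eqref{eq:order} every morphism $A[1]\to P_x$ factors through it. Thus $N_x$ is the image of $\Hom(A,P_x[-1])$ in $\Hom(A,C_x)$. Finally, the kernel of $\cH^{q+1}(A)^{\oplus r}\to\cH^{q+1}(C_x)$ is torsion-free at $x$. By the choice of $i$ and $q$, it follows that
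\begin{equation}\label{eq:unsaturated}
\cH^q(C_x)_x\text{ is torsion-free, and its submodule }N_x\cH^q(A)_x\text{ is not saturated.}
\end{equation}

\smallskip
\emph{Step 2: The objects.}
Let $x_1,\dots,x_m\in\Theta$ be points such that $p_1,\dots,p_k,x_1,\dots,x_m$ are in very general position, and let $c_1,\dots,c_m$ be positive integers. We call these data a \emph{configuration}. Let $\pi\colon S\to X$ be the blow-up of the $x_i$, with exceptional curves $\ell_i$. The morphism $C_{x_i}\to\cO_{x_i}=\pi_*\cO_{\ell_i}$ gives by adjunction a triangle
\[
F_i\to\pi^*C_{x_i}\to\cO_{\ell_i},\qquad\text{with }\ \pi_*F_i=P_{x_i}[-1].
\]
We set
\[
E=\pi^*A[q],\qquad F=\bigoplus_iF_i[q]^{\oplus c_i}.
\]
Recall that $\Ext^\bullet(\cO_{\ell_i},\pi^*B)=0$ for all $B\in\Db(X)$. So $\Ext^\bullet(F_i,\pi^*B)=\Ext^\bullet(C_{x_i},B)$, and there is an exact sequence
\[
\Hom(C_{x_i},P_{x_{i'}})=\Ext^1(\pi^*C_{x_i},F_{i'})\to\Ext^1(F_i,F_{i'})\to\Ext^2(\cO_{\ell_i},F_{i'}).
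\]
Its last term equals $\Ext^1(\cO_{\ell_i},\cO_{\ell_{i'}})=0$. Since $A$ is exceptional, \eqref{eq:CP} now gives (ii). Thus (i) and (ii) hold for every configuration.

\smallskip
\emph{Step 3: Choosing the configuration.}
Let $U$ be the generic fiber of $\cH^q(A)$. For a subspace $U'\subseteq U$, let $\delta_x(U')$ be the dimension of the subspace $N_xU'$ of the generic fiber of $\cH^q(C_x)$. Let $N=\Hom(E,F)$ and $M$ be as in Section~\ref{se:family}. Since $\Hom(\pi^*A,F_i)=\Hom(A,P_{x_i}[-1])$, we have $NU'=\bigoplus_i(N_{x_i}U')^{\oplus c_i}$. The dimension of this space is
\[
\delta(U')=\sum_ic_i\,\delta_{x_i}(U').
\]
Consider the subspaces which are the unique maximizer of $t\dim U'-\delta(U')$ for some real $t$. They form the Harder--Narasimhan flag
\[
0=U_0\subsetneq U_1\subsetneq\dots\subsetneq U_s=U.
\]
The spaces $U_{h-1}$ and $U_h$ are the smallest and the largest maximizer for
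\[
t_h=\frac{\delta(U_h)-\delta(U_{h-1})}{\dim U_h-\dim U_{h-1}}.
\]
Choose a configuration for which $s$ is as large as possible. Let $\cU_h\subseteq\cH^q(A)$ be the saturated subsheaf with generic fiber $U_h$.

Since $\Theta$ is not thin, we can choose one more point $x\in\Theta$, keeping very general position, at which all $\cU_h$ are subbundles and all $\cH^q(C_{x_i})$ are locally free. If $U'$ is the unique maximizer for $(\delta,t)$, then it is the unique maximizer for $(c\delta+\delta_x,ct)$ when $c\gg0$. So the flag of $c\delta+\delta_x$ refines that of $\delta$, and the two flags are equal by the maximality of $s$. We use the configuration consisting of the $x_i$ with weights $cc_i$ and of $x$ with weight $1$. From now on $S,E,F,N,M$ and $t_h$ refer to it.

\smallskip
\emph{Step 4: A curve through $x$.}
We work over the local ring $\cO_{X,x}$. Put
\[
\cV=\cH^q(C_x)_x\oplus\bigoplus_i\cH^q(C_{x_i})_x^{\oplus cc_i}.
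\]
This module is torsion-free. Let $\cV_h$ be the saturation of $N\cU_h$ in $\cV$; it is the direct sum of the saturations in the individual summands. By \eqref{eq:unsaturated}, there is a smallest $h\geq1$ such that $N_x\cU_h$ is not saturated in the first summand. Then
\[
N\otimes(\cU_h/\cU_{h-1})\longrightarrow\cV_h/\cV_{h-1}
\]
is not surjective. In particular its torsion-free target is nonzero, so $t_h>0$.

Take $t=t_h$. Then $M_-=(U_{h-1},NU_{h-1})$ and $M_+=(U_h,NU_h)$. For large $a=tb$ and general $R$, the induced map
\[
(\cU_h/\cU_{h-1})^a\longrightarrow\bigl((\cV_h/\cV_{h-1})^{\vee\vee}\bigr)^b
\]
is a map of free modules of equal rank. It is injective by Lemma~\ref{lem:kronecker}, and it is not surjective. So its determinant vanishes along a curve $D$ through $x$. As $x\notin Z$, we have $D\not\subseteq Z$.

Localize at the generic point of $D$, where $\pi$ is an isomorphism and all our modules are free. The cokernel of $\cU_h^a\to\cV_h^b$ is nonzero there, and it is torsion since $R$ is surjective on $M_+$. It embeds in the stalk of $\cH^0(\Cone R)$, since $R$ is injective on $M/M_+$. This proves (iii).
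\end{proof}

\subsection{Members of full exceptional collections}

\begin{theorem}\label{thm:sheaves}
Every member of a full exceptional collection on $X$ is a shift of a vector bundle or of a line bundle on a $(-1)$-curve.
\end{theorem}
\begin{proof}
By mutating the preceding members to the right, we may assume that the object is the first member $E_1$. By Lemma~\ref{lem:rationalcurves} and Proposition~\ref{prop:dichotomy}, we may assume that $B_0=\cH^\bullet(E_1)$ is locally free. It suffices to show $\Ext^2(B_0,B_0)=0$. For then $E_1$ is the direct sum of its shifted cohomology sheaves, and it is indecomposable.

Suppose otherwise. By Serre duality there is a nonzero morphism $\phi_0\colon B_0\to B_0(K_X)$. Apply Proposition~\ref{prop:construction} with $Z$ the zero locus of $\phi_0$, and put $B=\pi^*B_0$. Since $K_S-\pi^*K_X$ is effective and $\pi$-exceptional, $\phi_0$ induces a morphism $\phi\colon B\to B(K_S)$ which vanishes only on $\pi^{-1}(Z)$ and the exceptional curves.

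Let $Q=\Cone R$ for large $a=tb$ and general $R$, and put
\[
H=\cH^0(Q),\qquad H'=\cH^0(Q^\vee[1]).
\]
The complex $Q^\vee[1]$ is the cone of a general morphism $(F^\vee)^b\to(E^\vee)^a$, and the pair $(F^\vee,E^\vee)$ also satisfies \eqref{eq:vanishing}. By Theorem~\ref{thm:cones}, both $H$ and $H'$ have persistent torsion, say $T$ and $T'$. By the same theorem and Lemma~\ref{lem:rationalcurves} for $S$, all curves in the supports of $T$ and $T'$ are $K$-negative.

The spectral sequence of the derived dual gives a filtration of $H'$. Its successive quotients are a sheaf of finite length, $\sExt^1(H,\cO_S)$, and a torsion-free sheaf. The middle one surjects onto $\bar T^\sharp$ with kernel of finite length. Hence $\bar T'=\bar T^\sharp$.

We have $\Ext^\bullet(Q,\pi^*E_1)=0$, and therefore $\Ext^\bullet(Q^\vee,\pi^*E_1^\vee(K))=0$ by Serre duality. Lemma~\ref{lem:lift}~(i) gives $\Ext^1(H,B)=0=\Ext^1(H',B^\vee(K))$. So $H\oplus B$ and $H'\oplus B^\vee(K)$ have persistent torsion as well. By Proposition~\ref{prop:slope}, all subsheaves of
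\[
\cE=\bar T^\sharp\otimes B\qquad\text{and of}\qquad\bar T\otimes B^\vee(K)
\]
have $\chi\le0$. These two sheaves have opposite Euler characteristics by \eqref{eq:RR}. Thus $\chi(\cE)=0$, and all quotients of $\cE$ have $\chi\geq0$.

Let $I$ be the image of $\mathrm{id}\otimes\phi\colon\cE\to\cE(K)$. By Proposition~\ref{prop:construction}~(iii), the support of $I$ contains a curve, so $K\cdot c_1(I)<0$. But $I$ is a quotient and $I(-K)$ is a subsheaf of $\cE$. We obtain the contradiction
\[
0\ge\chi(I(-K))=\chi(I)-K\cdot c_1(I)>0.\qedhere
\]
\end{proof}

\section{Transitivity on Very General Blow-ups}\label{se:transitive}

Besides the theorem of Kuleshov--Orlov, we use two known results. The first is Perling's algorithm.

\begin{theorem}[{\cite{Per18}, \cite[Thm.~5.8]{Kuz17}}]\label{thm:perling}
Every exceptional basis of the numerical Grothendieck group of a rational surface can be transformed by mutations and sign changes into one with three or four elements of rank one and all other elements of rank zero.
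\end{theorem}

For the second, assume $k\ge4$. Let $h$ be the class of a line and let $e_1,\dots,e_k$ be the exceptional classes on $X$. The Weyl group $W_X$ is generated by the reflections of $\Pic(X)$ in the classes $e_i-e_{i+1}$ and $h-e_1-e_2-e_3$.

\begin{theorem}[{\cite{Nag60}, \cite[Ch.~VI]{DO88}}]\label{thm:nagata}
For each $w\in W_X$, the classes $w(e_1),\dots,w(e_k)$ are those of the exceptional curves of a morphism $X\to\bbP^2$ which blows up $k$ points in very general position. Every $(-1)$-curve on $X$ has class $w(e_k)$ for some $w\in W_X$.
\end{theorem}

Note that our notion of very general position is preserved here, because quadratic transformations act birationally over $\bbQ$ on configurations modulo projective equivalence. The use of the Weyl group in the next proof is adapted from \cite[\S\,4]{Kra22}.

\begin{theorem}\label{thm:transitive}
Any two full exceptional collections on $X$ are related by mutations and shifts.
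\end{theorem}
\begin{proof}
We use induction on $k$. For $k\le8$ the surface is del Pezzo, and the statement is \cite[Thm.~7.7]{KO94}. Let $k\geq9$.

Let $C$ be a $(-1)$-curve and let $p\colon X\to X'$ be its contraction. By \cite{Orl92}, $\Db(X)=\langle\cO_C(-1),p^*\Db(X')\rangle$. So if a full exceptional collection begins with $\cO_C(-1)$, its other members are the pullback of a full exceptional collection on $X'$. By Theorem~\ref{thm:nagata}, the induction hypothesis applies to $X'$. Hence all these collections lie in a single orbit $o(C)$ under mutations and shifts.

Every orbit is of this form. Indeed, by Theorem~\ref{thm:perling} it contains a collection with a member of rank zero. By Theorem~\ref{thm:sheaves} this member is a shift of some $\cO_C(d)$, and we can move it to the first position. Mutating the last member of a full exceptional collection through all the others applies the Serre functor to it. Thus twisting the whole collection by a multiple of $K$ does not change its orbit. Since $K\cdot C=-1$, we can arrange $d=-1$.

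It remains to show that $o(C)$ does not depend on $C$. If $C$ and $C'$ are disjoint, there is a full exceptional collection beginning with $\cO_C(-1),\cO_{C'}(-1)$. A mutation exchanges these two members, so $o(C)=o(C')$. Each generator $s$ of $W_X$ sends $e_k$ to $e_k$ or to $e_{k-1}$. So for any $w\in W_X$, the curves of classes $w(e_k)$ and $ws(e_k)$ are equal or disjoint. By induction on the length of $w$, they all give the same orbit as the curve of class $e_k$. By Theorem~\ref{thm:nagata}, these are all the $(-1)$-curves.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:linebundles}]
The class of a full exceptional collection is standard. Conversely, suppose the class of $(L_1,\dots,L_n)$ is standard. Applying suitable mutations and shifts to any full exceptional collection, we get a full exceptional collection $(E_1,\dots,E_n)$ with $[E_i]=[L_i]$. By Theorem~\ref{thm:sheaves}, each $E_i$ is an even shift of a line bundle. This line bundle has the same first Chern class as $L_i$, so it is $L_i$.
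\end{proof}

\section{Arbitrary Rational Surfaces}\label{se:special}

We pass to arbitrary rational surfaces by deformation, as Okawa--Uehara \cite[\S\,4.2]{OU15} did for $\Sigma_2$.

\begin{proof}[Proof of Theorem~\ref{thm:numerical}]
Let $\Lambda$ be the base field if it has characteristic zero, and its ring of Witt vectors otherwise. We first construct a smooth projective family $\cX$ with closed fiber $X$ over a power series ring over $\Lambda$.

If $X=\bbP^2$, take $\bbP^2_\Lambda$. Otherwise $X$ is an iterated blow-up of some $\Sigma_e$. Choose a class $\eta\in\Ext^1_{\bbP^1_\Lambda}(\cO(e),\cO)$ whose extension has balanced splitting type over the fraction field of $\Lambda$. The class $s\eta$ defines a family of ruled surfaces over $\Lambda[[s]]$ with closed fiber $\Sigma_e$ and generic fiber $\Sigma_0$ or $\Sigma_1$. For each point to be blown up, we adjoin two more power series variables and blow up the section through that point which has these variables as its local coordinates. The geometric generic fiber of the resulting family has characteristic zero. It is either $\bbP^1\times\bbP^1$ or a blow-up of $\bbP^2$ in points in very general position.

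Let $E_\bullet$ and $F_\bullet$ be full exceptional collections on $X$. Their members have no self-extensions of degree two, so they lift to perfect complexes on $\cX$ by \cite[Thm.~3.1.1, Prop.~3.6.1]{Lie06}. By Nakayama's lemma, the lifts form exceptional collections relative to the base. These are full. Indeed, the projection of a perfect complex to the orthogonal complement restricts to zero on $X$, so it vanishes because $\cX$ is proper over a local ring.

The two collections on the geometric generic fiber are defined over a countable algebraically closed subfield, which we embed in $\bbC$. By Theorem~\ref{thm:transitive}, or by \cite[Thm.~7.7]{KO94} for $\bbP^1\times\bbP^1$, some sequence $\sigma$ of mutations and shifts takes the first to the second. Mutations can be performed over the base and commute with restriction to fibers, and Euler pairings are constant in families. Hence on $X$ we have
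\[
\chi(\sigma(E_\bullet)_i,E_j)=\chi(F_i,E_j)\qquad\text{for all }i,j.
\]
The classes of the $E_j$ generate $\Kn(X)$, so $[\sigma(E_\bullet)_i]=[F_i]$ for all $i$.
\end{proof}

To prove Conjecture~\ref{conj} for all rational surfaces, it remains to relate two full exceptional collections with the same classes. This is condition~(b) in the introduction of \cite{Kra22}. Our induction does not extend to this problem, since on a special surface a member of rank zero need not be torsion.

\begin{example}\label{ex:F3}
Let $C$ be the negative section and $f$ a fiber of $\Sigma_3$. The collection $(\cO,\cO(f),\cO(C+f),\cO(C+2f))$ is full and exceptional, and
\[
H^\bullet(\cO(C+f))=H^\bullet(\bbP^1,\cO(1)\oplus\cO(-2))=\bbC^2\oplus\bbC[-1].
\]
Mutate $\cO(f)$ to the right, and then $\cO(C+f)$ to the left. The resulting collection contains
\[
A=\Cone\bigl(\cO^{2}\oplus\cO[-1]\to\cO(C+f)\bigr).
\]
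Here $\cH^{-1}(A)=\cO(-f)$, and $\cH^0(A)$ is an extension of $\cO$ by $\cO_C(-2)$. So $A$ has rank zero but is supported on the whole surface.
\end{example}

\end{document}
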